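\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\pl}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\olp}{\ol\pl}
\newcommand{\ho}{\mathbin{\widehat\otimes}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\stat}[2]{\paragraph{{\sc #1}}{\em #2}\par\medskip}
\newcommand{\pf}{{\sl Proof.} }
\newcommand{\fin}{\hfill$\Box$\par\medskip}

\begin{document}

\title{\bf The union problem and the Levi problem for $\olp$-cohomology in higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On an open subset of a Stein manifold, a form which is $\olp$-exact on all relatively compact open subsets is shown to be $\olp$-exact. The Behnke--Stein theorem on increasing unions therefore holds for Dolbeault cohomology in every degree. We also prove that the vanishing of this cohomology in degrees $\ge q$ is a local property of the boundary, under a topological finiteness condition which holds for all continuous and all subanalytic boundaries.
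\end{abstract}

{\small\noindent {\em Subject classification:} 32F10, 32E40, 32C35, 32A26.\\
{\em Keywords:} Levi problem, union problem, $q$-convexity, Dolbeault cohomology.}

\setcounter{section}{-1}
\section{Introduction}

We shall extend the theorems of Behnke--Stein and of Oka to cohomology of arbitrary degree, in the following form.

\stat{Theorem 0.1}{Let $X$ be a Stein manifold, $E$ a holomorphic vector bundle on $X$, $D$ an open subset of $X$, and $q\ge1$.

(i) Let $D$ be the union of an increasing sequence of open sets $D^\nu$. Then a smooth $E$-valued $(0,q)$-form on $D$ which is $\olp$-exact on each $D^\nu$ is $\olp$-exact on $D$. In particular, if $H^q(D^\nu,E)=0$ for all $\nu$, then $H^q(D,E)=0$.

(ii) Let $D$ be tame, and suppose that each point of $bD$ has a neighborhood $V$ such that $H^j(D\cap V,\cO)=0$ for all $j\ge q$. Then $H^j(D,E)=0$ for all $j\ge q$.}

Here $D$ is called {\em tame} if every neighborhood $V$ of a boundary point contains a neighborhood $V'$ of that point for which the map
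$$H_*(D\cap V';\C)\longrightarrow H_*(D\cap V;\C)$$
of singular homology has finite rank. It suffices that $D\cap V$ have finite Betti numbers for arbitrarily small $V$. Thus subanalytic open sets are tame. So are open sets lying locally on one side of a continuous graph, and finite transversal unions and intersections of $\cC^1$ domains. Part (i) requires nothing of the boundaries, and nothing in degrees other than $q$.

Recall that an $n$-dimensional manifold is $q$-complete if it has a smooth exhaustion function whose Levi form has at least $n-q+1$ positive eigenvalues everywhere.

\stat{Corollary 0.2}{Let $X$, $E$, $D$ be as above.

(a) If $D$ is an increasing union of $q$-complete open sets, or if $D$ is tame and locally $q$-complete, then $H^j(D,E)=0$ for $j\ge q$.

(b) If $D$ is an increasing union of open sets $D^\nu$ with $H^q(D^\nu,E)$ separated, then $H^q(D,E)$ is separated.}

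For (a), combine Theorem 0.1 with the vanishing theorem of Andreotti and Grauert \cite{AG}. For (b), note that a limit of exact forms on $D$ is exact on each $D^\nu$, and apply (i).

When $q=1$ these vanishing theorems come down to the classical results of Behnke--Stein \cite{BS}, Oka \cite{Ok} and Docquier--Grauert \cite{DG}. The ambient Stein manifold is essential. An abstract increasing union of Stein manifolds need not be Stein (Forn\ae ss \cite{Fo}), and then its group $H^1(\cdot,\cO)$ is not separated (Markoe \cite{Ma}, Silva \cite{Sil}). A locally Stein open subset of a singular Stein space need not be Stein either (Kusakabe--Ohsawa \cite{KO}). The survey \cite{Col} gives the history of both questions.

For $q>1$, the conclusion of Corollary 0.2(a) is well known in degrees $j\ge q+1$; compare V\^aj\^aitu \cite{Va}. The difficulty lies in degree $q$. There the usual passage to the limit \cite{AG} requires a Runge hypothesis on the pairs $(D^{\nu+1},D^\nu)$. For $q=1$ one removes this hypothesis by means of the boundary distance, but for $q>1$ the distance only leads to $q$-convexity with corners, which does not imply vanishing in degree $q$. To our knowledge, the union problem in degree $q$ had remained open. For the Levi problem, the closest earlier result concerns smooth boundaries \cite{EV}.

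\stat{Theorem of Eastwood and Vigna Suria.}{Let $D$ be a domain with $\cC^2$ boundary in a Stein manifold. Then $H^j(D,\cO)=0$ for all $j\ge q$ if and only if the Levi form of $bD$ has at most $q-1$ negative eigenvalues at each point. In that case $D$ is $q$-complete.}

Vanishing in degree $q$ for locally $q$-complete sets is asserted by Alaoui in \cite{Al2}; see also \cite{Al1}. The statement in \cite{Al2} allows any Stein space as ambient space, and in that generality it conflicts with \cite{KO}. We do not use it, and the local hypothesis of Theorem 0.1(ii) is only cohomological.

Two limitations should be stated. We have not been able to remove tameness from (ii). Also, our coefficients are bundles on $X$; we make no claim about coherent sheaves defined only on $D$.

The kernel in our proof of (ii) is written in a form modelled on Barkatou \cite{Ba}. He attaches forms to simplices so that differentiation corresponds to taking the boundary (the Koppelman lemma). He then subdivides until a single local choice serves for each simplex, and deforms the error terms until they vanish for reasons of bidegree. We attach forms to small simplices in $D$, with regularized integration currents in place of Cauchy--Fantappi\`e forms. The resulting kernel carries a closed form given near one fixed compact set to a closed form on a neighborhood of the diagonal. After deforming the latter into a single bidegree and shrinking its support, we find that closed forms are exact on relatively compact sets. The argument is a higher-degree analogue of the Cartan--Thullen lemma \cite{CT}, and was also guided by the convolution of sheaves with balls studied in \cite{KS}.

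Passing from relatively compact sets to $D$ is the content of (i), and needs a second idea. Closed forms can be differentiated as well as multiplied by holomorphic functions. We show that a decreasing sequence of modules of holomorphic functions over the Weyl algebra becomes stationary when closures are taken on a compact set. This is an analytic version of the finite length of holonomic modules (Bernstein \cite{Be}). Its proof makes quantitative Joseph's proof of Bernstein's inequality, which can be found in \cite{Cou}.

Section 1 collects the tools: cohomology with parameters (1.2), the bumping method (1.3), the reduction to $\C^n$ (1.4) and a topological lemma (1.5). The kernel is built in 2.1, deformed in 2.2 and applied in 2.3. Section 3 contains the chain condition and the passage to the limit.

\section{Preliminaries and notations}

\paragraph{1.1.}
For a complex manifold $V$, let $\cE^{p,j}(V)$ be the Fr\'echet space of smooth $(p,j)$-forms, and put $H^j(V)=H^j(V,\cO)$. We call $V$ {\em $q$-acyclic} if $H^j(V)=0$ for all $j\ge q$. An open set $D\subset X$ is {\em locally $q$-acyclic} if each point of $X$ has an open neighborhood $V$ with $D\cap V$ $q$-acyclic. This condition, like the one defining tameness, holds automatically at points outside $bD$.

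We write $B(p,r)$ for the open Euclidean ball, and $P_r=\{a\in\C^n:\max|a_i|<r\}$.

\paragraph{1.2. Cohomology with parameters.}
We use two standard facts from \cite{Gro}. The completed tensor product with a nuclear Fr\'echet space preserves short exact sequences of Fr\'echet spaces. The completed tensor product of spaces of smooth functions, with or without prescribed compact supports, is the corresponding space on the product.

For a nuclear Fr\'echet space $\Lambda$, let $H^j(V;\Lambda)$ be the cohomology of $\cE^{0,\bullet}(V)\ho\Lambda$. Denote by $Z^j$ the space of closed $(0,j)$-forms on $V$. Tensoring the sequences $0\to Z^{j-1}\to\cE^{0,j-1}(V)\to Z^j\to0$ gives
\begin{equation}\tag{1.1}
H^j(V;\Lambda)=0\quad\text{for $j\ge q$, if $V$ is $q$-acyclic.}
\end{equation}
If $S\subset\C^k$ is a Stein open set, then $\cE^{0,\bullet}(S)$ is a resolution of $\cO(S)$. Hence
\begin{equation}\tag{1.2}
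H^j(V\times S)=H^j(V;\cO(S)),
\end{equation}
compatibly with restrictions in $V$ and in $S$.

\stat{Lemma 1.1}{Let $V$ be $q$-acyclic, $S\subset\C^k$ a Stein open set, and $h:V\to\C^k$ holomorphic. Then $V\times S$ and $h^{-1}(S)$ are $q$-acyclic.}

\pf The first assertion follows from (1.1) and (1.2). The manifold $h^{-1}(S)$ is isomorphic to the submanifold $\{(v,s):s=h(v)\}$ of $V\times S$. The Koszul complex of the functions $s_i-h_i(v)$ is a finite left resolution of its structure sheaf by free sheaves of finite rank. The long exact sequences give the second assertion.\fin

In particular, the local hypothesis in Theorem 0.1(ii) is necessary.

Let $\cC^j(V,r)$ be the space of smooth $(0,j)$-forms on $V\times\C^n$ supported in $V\times\ol P_r$. Let $\Lambda_r$ be the nuclear Fr\'echet space of families $(m_\alpha)_{\alpha\in\mathbb N^n}$ such that $\sup_\alpha|m_\alpha|r^{-|\alpha|}(1+|\alpha|)^k<\infty$ for all $k$.

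\stat{Lemma 1.2}{There are isomorphisms $H^{n+j}(\cC^\bullet(V,r))\simeq H^j(V;\Lambda_r)$, compatible with shrinking $V$ and increasing $r$.}

\pf Take first $n=1$, and let $\mathcal D_r$ be the space of smooth functions on $\C$ supported in $\ol P_r$. We claim that
$$0\longrightarrow\mathcal D_r\xrightarrow{\ \pl/\pl\ol a\ }\mathcal D_r\xrightarrow{\ m\ }\Lambda_r\longrightarrow0,
\qquad m_k(\varphi)=\int a^k\varphi(a)\,d\lambda(a),$$
is exact. The Cauchy transform $u=\varphi*(\pi a)^{-1}$ is the unique solution of $\pl u/\pl\ol a=\varphi$ vanishing at infinity. It is smooth, and equals $\pi^{-1}\sum m_ka^{-k-1}$ for $|a|>r$. So $m(\varphi)\in\Lambda_r$, and $m(\varphi)=0$ exactly when $u\in\mathcal D_r$. Conversely, for $m\in\Lambda_r$ this series is smooth on $\{|a|\ge r\}$. If $u$ is a smooth extension of it to $\C$, then $\pl u/\pl\ol a$ has the moments $m$.

For general $n$, the complex $\cC^\bullet(V,r)$ is the completed tensor product of $\cE^{0,\bullet}(V)$ and $n$ copies of $\mathcal D_r\to\mathcal D_r$. Apply the exact sequence to each copy in turn. The resulting isomorphism is given by taking moments, whence the compatibilities.\fin

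\paragraph{1.3. The bumping method.}
In this paragraph $\Omega\subset\C^n$ is a Stein open set, $\psi$ is a smooth strictly plurisubharmonic exhaustion function on $\Omega$, and $D$ is locally $q$-acyclic in $\Omega$. We put
$$D_t=D\cap\{\psi<t\}.$$
The next lemma is obtained by Grauert's classical argument \cite{Gra}.

\stat{Lemma 1.3}{Each $D_t$ is $(q+1)$-acyclic, and the restriction $H^q(D_t)\to H^q(D_s)$ is surjective for $s<t$.}

\pf Fix $t$. By Lemma 1.1 we can cover $\{\psi\le t+1\}$ by balls $B_1,\dots,B_k\subset\Omega$ with $D\cap B_i$ $q$-acyclic. Choose smooth $\chi_i\ge0$ with compact support in $B_i$, whose sum is at most $1$ and equals $1$ on $\{\psi\le t+1\}$. There is $\eta_0\in(0,1)$ such that the functions
$$\psi_i=\psi-\eta(\chi_1+\dots+\chi_i),\qquad 0\le i\le k,$$
are plurisubharmonic for $0\le\eta\le\eta_0$.

For $s\le t$ let $U_i=D\cap\{\psi_i<s\}$. Then $U_0=D_s$, $U_k=D_{s+\eta}$ and $U_i=U_{i-1}\cup(U_i\cap B_i)$. By Lemma 1.1, both $U_i\cap B_i$ and $U_{i-1}\cap B_i$ are $q$-acyclic. The Mayer--Vietoris sequence shows that $H^j(U_i)\to H^j(U_{i-1})$ is surjective for $j=q$ and bijective for $j>q$. Finitely many such steps lead from any $D_s$ to $D_t$, and $D_s$ is empty for $s\le\min\psi$.\fin

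\stat{Lemma 1.4}{Let $t_0<t_1<t_2$ and $0<\delta\le\varepsilon$.

(i) The complex $\cC^\bullet(D_{t_1},\varepsilon)$ is exact in degrees $>n+q$.

(ii) For every closed $\varphi\in\cC^{n+q}(D_{t_1},\varepsilon)$ there are a closed $\varphi'\in\cC^{n+q}(D_{t_2},\delta)$ and $\chi\in\cC^{n+q-1}(D_{t_0},3\varepsilon)$ such that $\varphi=\varphi'+\olp\chi$ on $D_{t_0}\times\C^n$.}

\pf Part (i) follows from Lemmas 1.2, 1.3 and (1.1).

For (ii), choose $t_0<t'<t_1$ and $(2\varepsilon)^{-2}<\beta<\varepsilon^{-2}$. The function
$$\Psi(x,b)=e^{\lambda(\psi(x)-t')}+\sum_{i=1}^ne^{\lambda(|b_i|^2-\beta)}$$
is a strictly plurisubharmonic exhaustion of $\Omega\times\C^n$. For large $\lambda>0$,
$$\{\psi\le t_0\}\times\ol P_{1/(2\varepsilon)}\subset\{\Psi<1\}\subset\{\psi<t_1\}\times P_{1/\varepsilon}.$$
Moreover $\Psi$ is bounded on $\{\psi\le t_2\}\times\ol P_{2/\delta}$.

Let $\gamma\in H^q(D_{t_1};\Lambda_\varepsilon)$ be the class of $\varphi$. By (1.2), the map $(m_\alpha)\mapsto\sum m_\alpha b^\alpha$ sends $\gamma$ to a class in $H^q(D_{t_1}\times P_{1/\varepsilon})$. The set $D\times\C^n$ is locally $q$-acyclic by Lemma 1.1. So Lemma 1.3, applied with $\Psi$, yields a class in $H^q(D_{t_2}\times P_{2/\delta})$ having the same restriction to $D_{t_0}\times P_{1/(2\varepsilon)}$.

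Taylor coefficients define continuous maps $\cO(P_{2/\delta})\to\Lambda_\delta$ and $\cO(P_{1/(2\varepsilon)})\to\Lambda_{3\varepsilon}$. We thus obtain $\gamma'\in H^q(D_{t_2};\Lambda_\delta)$ with the same image as $\gamma$ in $H^q(D_{t_0};\Lambda_{3\varepsilon})$. By Lemma 1.2 this is (ii).\fin

\paragraph{1.4. Reduction to $\C^n$.}
We may take $X$ connected, and embed it as a closed submanifold of some $\C^n$. It has a Stein neighborhood $\Omega$ with a holomorphic retraction $\varpi:\Omega\to X$ which is a submersion (\cite{DG}, \cite{Siu}). Also $E$ is a direct summand of a trivial bundle.

If $f$ is a form on $D$, a primitive of $\varpi^*f$ on $\varpi^{-1}(D)$ restricts to a primitive of $f$. The hypothesis of Theorem 0.1(i) is preserved under pull-back. Locally $\varpi$ is a projection $V\times B\to V$ with $B$ a ball, and $\varpi^{-1}(D)$ is $(D\cap V)\times B$. Hence tameness is preserved, and so is local $q$-acyclicity, by Lemma 1.1.

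From now on, therefore, $X=\Omega$ is a Stein open subset of $\C^n$ and $E$ is the trivial line bundle.

\paragraph{1.5. A lemma from Algebraic Topology.}
Chains are smooth singular chains with complex coefficients. An affine simplex is written $\tau=[p_0,\dots,p_k]$, with repetitions allowed, and
$\pl\tau=\sum(-1)^i[p_0,\dots,\widehat{p_i},\dots,p_k]$. The following is an acyclic carrier argument, of the kind used in \cite{Wi}. It is the only place where tameness enters.

\stat{Lemma 1.5}{Let $D\subset\Omega$ be tame, $L\subset\Omega$ compact, and $\varepsilon>0$. There exist $r\in(0,\varepsilon)$ and a compact set $K\subset D$ with the following property. To each affine simplex $\tau=[p_0,\dots,p_k]\subset D\cap L$ of diameter $<r$, with $k\le2n$, one can assign a $k$-chain $\Phi(\tau)$ in $K\cap B(p_0,\varepsilon)$, in such a way that
$$\pl\Phi(\tau)=\Phi(\pl\tau)$$
and the coefficients of each $\Phi([p_0])$ have sum $1$.}

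\pf We choose radii by descending induction, starting from $r_{2n}=\varepsilon$. Given $r_k$, put $B''_p=B(p,r_k/2)$ for $p\in L$. Choose $B'_p=B(p,\rho_p)\subset B''_p$ such that $H_*(D\cap B'_p)\to H_*(D\cap B''_p)$ has finite rank. Let $F_k\subset L$ be a finite set such that the balls $B(p,\rho_p/4)$, $p\in F_k$, cover $L$. Put $r_{k-1}=\min_{F_k}\rho_p/8$, and finally $r=r_{-1}$.

By ascending induction we now construct compact sets $\emptyset=K_{-1}\subset K_0\subset\cdots$ in $D$ and, for each $k$-simplex $\tau$ as in the statement, a $k$-chain $\Phi(\tau)$ in $K_k$ and a $(k+1)$-chain $T(\tau)$ in $D$. Both chains are to lie in $B(p_0,r_k)$ and to satisfy
\begin{equation}\tag{1.3}
\pl\Phi(\tau)=\Phi(\pl\tau),\qquad \pl T(\tau)+T(\pl\tau)=\Phi(\tau)-\tau.
\end{equation}

Suppose this done in dimensions $<k$. For $p\in F_k$, the set $K_{k-1}\cap\ol B(p,\rho_p/2)$ is contained in a finite union of open balls in $D\cap B'_p$. Such a union has finite-dimensional homology. So there is a compact $Q'_p\subset D\cap B'_p$ such that every cycle in $K_{k-1}\cap\ol B(p,\rho_p/2)$ which bounds in $D\cap B'_p$ bounds in $Q'_p$. By the choice of $B'_p$, there is also a compact $Q''_p\subset D\cap B''_p$ such that every cycle in $D\cap B'_p$ is homologous in $D\cap B''_p$ to a cycle in $Q''_p$. Put
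$$K_k=K_{k-1}\cup\bigcup_{p\in F_k}(Q'_p\cup Q''_p).$$

Given $\tau$, pick $p\in F_k$ with $|p-p_0|<\rho_p/4$. The chains $\tau$, $\Phi(\pl\tau)$ and $T(\pl\tau)$ lie in $B(p_0,2r_{k-1})\subset B(p,\rho_p/2)$. By (1.3) for the faces, $\Phi(\pl\tau)=\pl(\tau+T(\pl\tau))$. Hence $\Phi(\pl\tau)=\pl c$ for a chain $c$ in $Q'_p$; when $k=0$ we take $c=0$.

Now $z=\tau+T(\pl\tau)-c$ is a cycle in $D\cap B'_p$. Choose a cycle $z'$ in $Q''_p$ and a chain $T(\tau)$ in $D\cap B''_p$ with $\pl T(\tau)=z'-z$, and set $\Phi(\tau)=c+z'$. Then (1.3) holds, and $B''_p\subset B(p_0,r_k)$. This completes the induction.

Take $K=K_{2n}$. The last assertion follows from (1.3) for $k=0$.\fin

\section{Solving $\olp$ on relatively compact subsets}

\paragraph{2.0. Notations.}
In this section $D\subset\Omega$ is tame and locally $q$-acyclic, and $D_t$ is as in 1.3. Fix an open set $G\Subset D$. Choose $\varepsilon>0$ and $t_0<t_1$ with
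\begin{equation}\tag{2.1}
\ol G+\ol P_{3\varepsilon}\subset D_{t_0}.
\end{equation}
Points of $D\times\C^n$ are written $(x,y)$. We put $\pi(x,y)=y$ and $dy=dy_1\wedge\dots\wedge dy_n$. A form on $D_t\times\C^n$ has {\em width $\le s$} if $y-x\in\ol P_s$ on its support. The biholomorphism $(x,y)\mapsto(x,y-x)$ identifies the $(0,j)$-forms of width $\le s$ with $\cC^j(D_t,s)$.

If $V+\ol P_s\subset D_t$, then $\pi$ is proper over $V$ on the support of such a form, so the fiber integral $\pi_*$ is defined on $V$. It commutes with $d$ and lowers the bidegree by $(n,n)$.

\paragraph{2.1. Construction of the kernel.}

\stat{Proposition 2.1}{There exist a compact set $K\subset D$ and a smooth $d$-closed $2n$-form $\Theta$ on $D_{t_1}\times\C^n$, of width $\le\varepsilon$ and supported in $D_{t_1}\times K$, such that $\pi_*\Theta=1$ on $G$.}

The point is that $y$ stays in $K$ even when $x$ approaches $bD$.

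\medskip
\pf Apply Lemma 1.5 with $L=\{\psi\le t_1\}$ and $\varepsilon/3$, obtaining $r$, $\Phi$ and a compact set $K^0$. Choose a smooth function $\theta$ of integral $1$ with compact support in $B(0,\varepsilon/3)$, such that $K=K^0+\operatorname{supp}\theta$ lies in $D$.

For a $k$-simplex $\tau$ as in that lemma, let $\Theta[\tau]$ be the convolution of $\theta$ with the integration current of $\Phi(\tau)$. It is a smooth $(2n-k)$-form in $y$, supported in $K$. After multiplication by signs depending only on $k$, and extension by linearity, these forms satisfy the Koppelman-type identities
\begin{equation}\tag{2.2}
d\,\Theta[\tau]=\Theta[\pl\tau],\qquad\int\Theta[p_0]=1.
\end{equation}

Take a locally finite rectilinear triangulation of the bounded open set $D_{t_1}$. Subdivide it barycentrically until all simplices have diameter $<r$. Let $(\lambda_v(x))$ be a smooth partition of unity subordinate to the open stars of the vertices. For $0\le k\le2n$ put
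$$\Theta_k=\sum_{v_0,\dots,v_k}\lambda_{v_0}\,d\lambda_{v_1}\wedge\dots\wedge d\lambda_{v_k}\wedge\Theta[v_0,\dots,v_k].$$
Near a given $x$ only the vertices of one simplex occur, and the indices run independently over these. Use (2.2) to compute $d_y\Theta_{k+1}$. The faces which omit $v_i$ with $i\ge1$ contribute nothing, because $\sum d\lambda_v=0$. Since $\sum\lambda_v=1$, the remaining face gives
$$d_y\Theta_{k+1}=(-1)^{k+1}d_x\Theta_k.$$
Also $d_y\Theta_0=0$ and $d_x\Theta_{2n}=0$ for reasons of degree. Therefore
$$\Theta=\sum_{k=0}^{2n}(-1)^{k(k-1)/2}\,\Theta_k$$
is closed. On its support we have $y\in K$ and $|y-x|\le r+2\varepsilon/3\le\varepsilon$.

Let $y_0\in G$. For $0\le s\le1$ and $a\in P_{2\varepsilon}$ put $j_s(a)=(y_0-sa,\,y_0+(1-s)a)$. By (2.1) the form $j_s^*\Theta$ is defined, and its support lies in $\ol P_\varepsilon$. By Stokes' theorem its integral does not depend on $s$. For $s=0$ the integral is $\sum\lambda_v(y_0)\int\Theta[v]=1$. For $s=1$ it is $(\pi_*\Theta)(y_0)$.\fin

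\paragraph{2.2. Deformation into a single bidegree.}

\stat{Lemma 2.2}{Let $\Xi$ be a $d$-closed form of degree $3n+q$ and width $\le\varepsilon$ on $D_{t_1}\times\C^n$, divisible by $dy$. Let $t_2>t_1$ and $0<\delta\le\varepsilon$. Then
$$\Xi=\Xi'+d\Upsilon\qquad\text{on }D_{t_0}\times\C^n,$$
where $\Xi'$ is a closed $(2n,n+q)$-form of width $\le\delta$ on $D_{t_2}\times\C^n$, and $\Upsilon$ has width $\le3\varepsilon$ and is divisible by $dy$.}

\pf Write $\Xi=\sum_{p=0}^n\Xi_p$, with $\Xi_p$ of bidegree $(n+p,2n+q-p)$. Suppose that the first nonzero component $\Xi_p$ has $p<n$. Then $\olp\Xi_p=0$, so
$$\Xi_p=\sum_{|I|=p}dy\wedge dx_I\wedge\varphi_I,$$
where the $\varphi_I$ are $\olp$-closed $(0,2n+q-p)$-forms of width $\le\varepsilon$. As $2n+q-p>n+q$, Lemma 1.4(i) gives $\varphi_I=\olp\chi_I$ with $\chi_I$ of width $\le\varepsilon$. Subtracting $(-1)^{n+p}d\sum dy\wedge dx_I\wedge\chi_I$ from $\Xi$ removes $\Xi_p$, and changes no other component except $\Xi_{p+1}$.

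After at most $n$ steps there remains a form $dy\wedge dx_1\wedge\dots\wedge dx_n\wedge\varphi$, with $\varphi$ a closed $(0,n+q)$-form of width $\le\varepsilon$. Apply Lemma 1.4(ii) to $\varphi$, and note that $d=\olp$ on forms of holomorphic degree $2n$.\fin

Fix an open set $W$ with $K\cup\ol G\subset W\Subset D$. Let $Z(V)$ denote the Fr\'echet space of closed $(n,q)$-forms on an open set $V$.

\stat{Lemma 2.3}{Let $W\Subset W'\Subset D$. For every $g\in Z(W)$ there are $g'\in Z(W')$ and $v\in\cE^{n,q-1}(G)$ with $g=g'+\olp v$ on $G$.}

\pf Since $K\subset W$, the form $\Xi=\pi^*g\wedge\Theta$ extends by zero to $D_{t_1}\times\C^n$. It satisfies the hypotheses of Lemma 2.2, and $\pi_*\Xi=g$ on $G$. Choose $t_2>t_1$ and $0<\delta\le\varepsilon$ with $\ol{W'}+\ol P_\delta\subset D_{t_2}$, and let $\Xi'$, $\Upsilon$ be given by that lemma. Then $g'=\pi_*\Xi'$ belongs to $Z(W')$. By (2.1), $v=\pi_*\Upsilon$ is defined on $G$. It has degree $n+q-1$ and is divisible by $dy$, so its bidegree is $(n,q-1)$. Finally $g=g'+dv=g'+\olp v$ on $G$.\fin

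\paragraph{2.3. Exactness.}

\stat{Theorem 2.4}{For $j\ge q$, every closed $(0,j)$-form on $D$ is exact on $G$.}

\pf For $j>q$ this follows from Lemma 1.3. For $j=q$ we may multiply by $dy$. It suffices to prove that
$$N=\{g\in Z(W):\ g\text{ is $\olp$-exact on }G\}$$
is all of $Z(W)$. Fix $W\Subset W'\Subset D$ and $s>0$ with $\ol W+\ol P_s\subset W'$.

Let $\vartheta_1$ be a smooth radial function on $\C$, of integral $1$ and with compact support in $\{|a|<s\}$. Put $\vartheta=\vartheta_1\otimes\dots\otimes\vartheta_1$. By the mean value property, the Cauchy transform of $\delta_0-\vartheta_1$ is supported in $\{|a|\le s\}$. Telescoping the tensor product, we get $\delta_0-\vartheta=\sum\pl\kappa_i/\pl\ol a_i$ on $\C^n$, with distributions $\kappa_i$ supported in $\ol P_s$. Let $\iota_i$ be contraction with $\pl/\pl\ol y_i$. For $g'\in Z(W')$ we have $\pl g'/\pl\ol y_i=\olp\iota_ig'$, and hence
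\begin{equation}\tag{2.3}
g'-\vartheta*g'=\olp\sum_i\kappa_i*\iota_ig'\qquad\text{on }W.
\end{equation}

Let $\mathcal T$ be the closed subspace of $Z(W)\times Z(W')\times\cE^{n,q-1}(G)$ defined by $g=g'+\olp v$ on $G$. Define $A,B:\mathcal T\to Z(W)$ by
$$A(g,g',v)=g,\qquad B(g,g',v)=(\vartheta*g')|_W.$$
The map $A$ is surjective by Lemma 2.3, and $B$ is compact by Ascoli's theorem. By the theorem of Schwartz \cite{Sch}, a compact perturbation of a surjection of Fr\'echet spaces has range of finite codimension. By (2.3), the range of $A-B$ lies in $N$. Thus $Z(W)/N$ has finite dimension.

We finish with Laufer's argument \cite{La}. Multiplication by $y_1$ and the derivative $\pl/\pl y_1$, acting on coefficients, preserve $Z(W)$ and $N$. Their commutator is the identity. Taking traces on $Z(W)/N$ shows that this space is zero.\fin

\section{End of proof of Theorem 0.1}

By Theorem 2.4, part (ii) of Theorem 0.1 follows from part (i), applied in each degree $j\ge q$ to an exhaustion of $D$ by relatively compact open sets. It remains to prove (i). In this section $D$ is an arbitrary open subset of $\C^n$.

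\paragraph{3.1. A descending chain condition.}
Let $Y$ be a finite disjoint union of open subsets of $\C^n$, each with its coordinates $z$. A linear subspace of $\cO(Y)$ is called a {\em Weyl submodule} if it is stable under multiplication by the $z_i$ and under the derivatives $\pl_i=\pl/\pl z_i$.

\stat{Proposition 3.1}{Let $N_1\supset N_2\supset\cdots$ be Weyl submodules of $\cO(Y)$, and let $Q\subset Y$ be compact. There is an index $k$ such that, for every $k'\ge k$, each element of $N_k$ is a uniform limit on $Q$ of elements of $N_{k'}$.}

We shall see that each strict decrease accounts for about $m^n$ vectors which are independent to an exponential accuracy. At this accuracy $\cO(Y)$ has room for only $O(m^n)$ such vectors.

Fix open sets $Q\subset Y_0\Subset Y_1\Subset\dots\Subset Y_4\Subset Y$, and let $\|\cdot\|_i$ be the norm of $L^2(Y_i)$. Put $\pl^{[\beta]}=\pl^\beta/\beta!$. For $m\ge1$, with all multi-indices running over $I_m=\{0,\dots,m-1\}^n$, define the sets of operators
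$$\mathcal A_m=\{z^{\gamma+\nu}\pl^{[\mu]}\},\qquad
\mathcal B_m=\{\pl^{[\mu]}z^\nu\pl^{[\delta]}\},\qquad
\mathcal F_m=\{z^\alpha\pl^{[\beta]}B:\ B\in\mathcal B_m\}.$$
Note that $\mathcal F_m$ contains $\mathcal B_m$ and all the $z^\alpha\pl^{[\beta]}$. Each of these operators is a product of at most five factors $z^\alpha$ or $\pl^{[\alpha]}$, $\alpha\in I_m$. Cauchy's inequalities therefore give $M\ge1$, depending only on the $Y_i$, such that
\begin{equation}\tag{3.1}
\|Ru\|_i\le M^m\|u\|_{i+1}\qquad(R\in\mathcal A_m\cup\mathcal F_m,\ u\in\cO(Y),\ 0\le i\le3).
\end{equation}

\stat{Lemma 3.2}{Let $P=\sum_{\alpha,\beta\in I_m}p_{\alpha\beta}z^\alpha\pl^{[\beta]}$. For each $(\alpha,\beta)$ there is an identity
$$p_{\alpha\beta}\,\mathrm{Id}=\sum_ic_iA_iPB_i,\qquad A_i\in\mathcal A_m,\quad B_i\in\mathcal B_m,\quad\sum_i|c_i|\le2^{5nm}.$$}

\pf Give $z^\alpha\pl^\beta$ the symbol $z^\alpha\xi^\beta$. The commuting operations $\Delta_iP=[\pl_i,P]$ and $\Gamma_iP=[P,z_i]$ act on symbols as $\pl/\pl z_i$ and $\pl/\pl\xi_i$. The operation $P\mapsto z^\gamma P\pl^\delta$ multiplies the symbol by $z^\gamma\xi^\delta$. The number $p_{\alpha\beta}$ is the value at the origin of the symbol of $\Gamma^\beta\Delta^\alpha P/\alpha!$. Taylor's formula, centered at $(z,\xi)$, therefore gives
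$$p_{\alpha\beta}\,\mathrm{Id}=\sum_{\gamma,\delta}(-1)^{|\gamma|+|\delta|}\binom{\alpha+\gamma}{\gamma}\,z^\gamma\,\frac{\Gamma^{\beta+\delta}\Delta^{\alpha+\gamma}P}{(\alpha+\gamma)!}\,\pl^{[\delta]}.$$
Only terms with $\mu=\alpha+\gamma$ and $\nu=\beta+\delta$ in $I_m$ occur. Substitute
$$\frac{\Gamma^\nu\Delta^\mu P}{\mu!}=\sum_{\mu'+\mu''=\mu}\ \sum_{\nu'+\nu''=\nu}(-1)^{|\mu''|+|\nu'|}\binom{\nu}{\nu'}\,z^{\nu'}\pl^{[\mu']}\,P\,\pl^{[\mu'']}z^{\nu''}.$$
The moduli of the coefficients then add up to at most $m^{3n}4^{nm}\le2^{5nm}$.\fin

For vectors in a Hilbert space, let $\vol(w_1,\dots,w_d)=\|w_1\wedge\dots\wedge w_d\|$. This is the product of the distances from each $w_i$ to the span of its predecessors, and it is $1$ if $d=0$.

\stat{Lemma 3.3}{Let $S$ be a finite subset of a Hilbert space, and $\eta>0$. There are $d\ge0$ and $w_1,\dots,w_d\in S$ with $\vol(w_1,\dots,w_d)\ge\eta^d$, such that every $w\in S$ can be written
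$$w=\sum_ic_iw_i+w',\qquad|c_i|\le1,\quad w'\perp w_1,\dots,w_d,\quad\|w'\|\le\eta.$$}

\pf Choose the family which maximizes $\eta^{-d}\vol(w_1,\dots,w_d)$, and decompose $w$ orthogonally. Comparison with the empty family gives the bound on the volume. Adjoining $w$ multiplies the volume by $\|w'\|$, and replacing $w_i$ by $w$ multiplies it by at least $|c_i|$.\fin

\stat{Lemma 3.4}{There are $C,c>0$, depending only on the $Y_i$, with the following property. If $u_1,\dots,u_d\in\cO(Y)$ satisfy $\|u_j\|_3\le1$, then their volume, in $L^2(Y_2)$ as well as in $L^2(Y_1)$, is at most $(Ce^{-c\,d^{1/n}})^d$.}

\pf Cover $\ol Y_2$ by $J$ polydiscs whose concentric doubles are relatively compact in $Y_3$. In the Bergman space of $Y_3$, the functions vanishing to order $l$ at all the centers form a subspace of codimension at most $Jl^n$. By the Schwarz lemma they satisfy $\|u\|_2\le C2^{-l}\|u\|_3$. So, with suitable constants, the singular values of the restriction map to $L^2(Y_2)$ satisfy $s_j\le Ce^{-2c\,j^{1/n}}$. The volume in $L^2(Y_2)$ is at most $s_1\cdots s_d$, and $\sum_{j\le d}j^{1/n}\ge\frac12d^{1+1/n}$. Restriction to $Y_1$ does not increase volumes.\fin

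\paragraph{{\sc Proof of Proposition 3.1.}}
Suppose the proposition false. After passing to a subsequence, there is for each $k$ an element $v_k\in N_k$ outside the closure of $N_{k+1}$ in $L^2(Y_0)$. Put
$$\eta=(2^{10n+1}M^2)^{-m}.$$

Fix $k$ for the moment, and write $v=v_k$. Let $H_i$ be the quotient of $L^2(Y_i)$ by the closure of $N_{k+1}$, with norm $|\cdot|_i$. Thus $|v|_0>0$. Since $N_{k+1}$ is a Weyl submodule, (3.1) also holds for the seminorms $|\cdot|_i$ on $\cO(Y)$.

Apply Lemma 3.3 to the image of $\mathcal B_mv$ in $H_2$, obtaining $B_1v,\dots,B_{d_k}v$. Note that $d_k\le m^{3n}$. Apply it also to the image of $\mathcal F_mv$ in $H_1$, obtaining $e_k$ vectors which span a subspace $L\subset H_1$. We claim that
\begin{equation}\tag{3.2}
d_ke_k\ge m^{2n}\qquad\text{for all large }m.
\end{equation}

Assume that $d_ke_k<m^{2n}$. There are $m^{2n}$ coefficients $p_{\alpha\beta}$ at our disposal. So we can find $P$ as in Lemma 3.2, with $\max|p_{\alpha\beta}|=1$, such that the image of $PB_iv$ in $H_1$ is orthogonal to $L$ for all $i\le d_k$. Each $z^\alpha\pl^{[\beta]}B_iv$ lies within $\eta$ of $L$. Hence $|PB_iv|_1\le m^{2n}\eta$.

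For any $B\in\mathcal B_m$ we have $Bv=\sum c_iB_iv+w$, with $|c_i|\le1$, $w\in\cO(Y)$ and $|w|_2\le\eta$. Consequently
$$|PBv|_1\le(m^{3n}+M^m)\,m^{2n}\eta\le2\cdot2^{5nm}M^m\eta.$$
Apply to $v$ the identity of Lemma 3.2 for a coefficient of modulus $1$. With (3.1), this gives
$$|v|_0\le2\cdot2^{10nm}M^{2m}\eta=2^{1-m},$$
which is false for large $m$. This proves (3.2).

Now fix $\ell\ge1$, and put $R_\ell=\max_{k\le\ell}\|v_k\|_4$. For large $m$, (3.2) gives $d_k+e_k\ge2m^n$ for all $k\le\ell$. So one of the sums $\sum_{k\le\ell}d_k$ and $\sum_{k\le\ell}e_k$ is at least $\ell m^n$. Call this sum $d$. We work in $L^2(Y_2)$ in the first case and in $L^2(Y_1)$ in the second.

List the $d$ functions selected above in blocks, in the order $k=\ell,\ell-1,\dots,1$. The functions of block $k$ belong to $N_k$, and those of the preceding blocks belong to $N_{k+1}$. Hence the volume of the whole list is at least the product, over $k$, of the volume of block $k$ modulo $N_{k+1}$. It is therefore at least $\eta^d$. On the other hand, by (3.1), each function $u$ of the list satisfies $\|u\|_3\le M^mR_\ell$. Lemma 3.4 yields
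$$(2^{10n+1}M^2)^{-m}=\eta\le C\,M^mR_\ell\,e^{-c\,\ell^{1/n}m}.$$
Take $m$-th roots and let $m\to\infty$. We find
$$c\,\ell^{1/n}\le\log(2^{10n+1}M^3).$$
As $c$ and $M$ do not depend on $\ell$, this is impossible for large $\ell$.\fin

\paragraph{3.2. Approximation and passage to the limit.}
The chain condition supplies the Runge property which the sets $D^\nu$ may lack.

\stat{Proposition 3.5}{Let $p\ge0$, and let $G\Subset D$ be open. There is an open set $W$, with $G\Subset W\Subset D$, having the following property. Whenever $W\subset W'\Subset D$, every closed $(0,p)$-form on $W$ is a limit in $\cE^{0,p}(G)$ of closed forms on $W'$.}

\pf Cover $\ol G$ by finitely many balls $V'_i$, with concentric balls $V'_i\Subset V_i\Subset D$. Put $V=\bigcup V_i$ and $V'=\bigcup V'_i$. Let $Y$ be the disjoint union of the intersections $V_{i_0}\cap\dots\cap V_{i_p}$. Let $Q\subset Y$ be the disjoint union of the corresponding intersections of the $\ol{V'_i}$. A holomorphic \v Cech $p$-cochain for the covering $(V_i)$ is an element of $\cO(Y)$.

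Choose an exhaustion $V\subset W_1\Subset W_2\Subset\cdots$ of $D$. Let $N_k$ be the space of cocycles whose class in $H^p(V,\cO)$ is the restriction of a class in $H^p(W_k,\cO)$. The $N_k$ decrease. They are Weyl submodules, because $z_i$ and $\pl_i$ are $\C$-linear endomorphisms of the sheaf $\cO$ on $D$. Let $k$ be given by Proposition 3.1, and put $W=W_k$.

Let $g$ be a closed $(0,p)$-form on $W$, and let $W'\subset W_{k'}$, $k'\ge k$. By Leray's theorem, the class of $g|_V$ is represented by some $c\in N_k$. Choose $c_\mu\in N_{k'}$ tending to $c$ uniformly on $Q$. Choose closed forms $g_\mu$ on $W_{k'}$ whose restrictions to $V$ represent the classes of the $c_\mu$.

Let $(\chi_i)$ be a partition of unity on $V'$ subordinate to $(V'_i)$. With a sign depending only on $p$, the Dolbeault isomorphism on $V'$ is induced by
$$\omega(c)=\pm\sum c_{i_0\dots i_p}\,\chi_{i_0}\,\olp\chi_{i_1}\wedge\dots\wedge\olp\chi_{i_p}.$$
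Therefore $g-g_\mu=\omega(c-c_\mu)+\olp h_\mu$ on $V'$ for some smooth $h_\mu$, this term being absent if $p=0$. Moreover $\omega(c-c_\mu)\to0$ in $\cE^{0,p}(V')$. Let $\chi$ be smooth, with compact support in $V'$, and equal to $1$ on $G$. The forms $g_\mu+\olp(\chi h_\mu)$ are closed on $W'$ and tend to $g$ on $G$.\fin

We can now prove Theorem 0.1(i). Let $f$ be a $(0,q)$-form on $D$ which is exact on each $D^\nu$. It is then exact on every relatively compact open subset of $D$. Choose an exhaustion $G_0\Subset G_1\Subset\cdots$ of $D$ such that $G_{k+1}$ contains the set $W$ which Proposition 3.5 assigns to $G_k$ for $p=q-1$.

We construct solutions $u_k$ of $\olp u_k=f$ on $G_{k+1}$, starting from any $u_1$. Given $u_k$, take a solution $u$ on $G_{k+2}$. Then $u_k-u$ is closed on $G_{k+1}$. By Proposition 3.5 we can add to $u$ a closed form on $G_{k+2}$, so that the sum $u_{k+1}$ satisfies
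$$\|u_{k+1}-u_k\|_{\cC^k(\ol G_{k-1})}\le2^{-k}.$$
The sequence $(u_k)$ converges with all derivatives on compact subsets of $D$. Its limit $u_\infty$ is a smooth form with $\olp u_\infty=f$. This proves (i), and with it Theorem 0.1.\fin

\end{document}
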